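\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{examples}[thm]{Examples}
\numberwithin{equation}{section}

\begin{document}

\title[Restriction-extension estimates]{Sharp $L^p$-$L^q$ restriction-extension estimates for hypersurfaces in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

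\begin{abstract}
The Fourier restriction theorem of Ikromov and M\"uller determines when convolution with the Fourier transform of a surface carried measure in $\RR^3$ maps $L^p$ to $L^{p'}$. For every real-analytic hypersurface we determine all pairs $(p,q)$, endpoints included, for which this operator maps $L^p$ to $L^q$. For smooth hypersurfaces of finite type we determine the range up to its boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S\subset\RR^3$ be a smooth hypersurface of finite type with surface measure $\si$, and let $d\mu=\eta\,d\si$, where $0\le\eta\in C_0^\infty(S)$. We ask for which exponents the restriction-extension operator $T_\mu f:=\mathcal F^{-1}(\widehat f\mu)$ satisfies
\begin{equation}\label{main}
\|T_\mu f\|_{L^q(\RR^3)}\le C\|f\|_{L^p(\RR^3)}.
\end{equation}
For $q=p'$ this is equivalent to the $L^p$-$L^2(\mu)$ Fourier restriction estimate. The question is local and affine invariant. We therefore take $S$ to be the graph of a function $\phi(x_1,x_2)$ with $\phi(0)=0$, $\nabla\phi(0)=0$, and call $(p,q)$ \emph{admissible} if \eqref{main} holds for all $\eta$ supported sufficiently near the origin. By duality it is enough to consider $q\le p'$. The pair $(1,\infty)$ is trivially admissible.

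On the line of duality the answer is the main theorem of \cite{IM1,IM2} (see also \cite{IM3}). Let $h^r$ be the restriction height of $\phi$, which is defined there by means of Newton polyhedra. We use its invariant form, denoted by $\tilde h^r$ in \cite{IM1}, which equals Varchenko's height if some linear coordinate system is adapted to $\phi$.

\begin{thm}[Ikromov and M\"uller]\label{IM}
If $\phi\not\equiv0$ is real-analytic, then $(p,p')$ is admissible if and only if $p'\ge 2h^r+2$. The same holds for smooth $\phi$ of finite type which satisfy the factorization Condition (R) of \cite{IM1}.
\end{thm}

Less is known off this line. If the Gaussian curvature does not vanish, the range is $1/p'+1/q\le1/2$, $\min\{p',q\}>3$; see \cite{Bo,BMO,G,BS}. Bak and Seeger \cite{BS} showed that a decay estimate $\widehat\mu(\xi)=O(|\xi|^{-1/h})$ implies \eqref{main} for $1/p'+1/q\le 1/(h+1)$, $\min\{p',q\}>h+2$. Particular degenerate surfaces are treated in \cite{MS,CS}, with applications to resolvents. The case $p=1$ is the integrability problem for $\widehat\mu$, studied for several classes of surfaces in \cite{ES,I,II}. Decay estimates alone, however, do not even give Theorem \ref{IM}.

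\subsection{Box conditions, and the case of analytic hypersurfaces}

A \emph{box} is a parallelepiped $R\subset\RR^3$, and $2R$ is its concentric double. For a neighborhood $U$ of $0$ in $S$, let $\si_R$ be the restriction of $\si$ to $U\cap R$. Consider the packing condition
\begin{equation}\tag{P}
\sum_i\frac{\si(U\cap R_i)^q}{|R_i|}\le C|R|^{q/p'}\quad\text{for all boxes $R_i\subset R$ with disjoint $2R_i$,}
\end{equation}
and the energy condition
\begin{equation}\tag{E}
\|\si_R*\si_R\|_2^2\le C|R|^{4/p'}\quad\text{for all boxes $R$.}
\end{equation}
Our main result leaves no exponent undecided.

\begin{thm}\label{A}
Let $\phi\not\equiv0$ be real-analytic, $1\le q\le p'\le\infty$ and $q<\infty$. The following are equivalent:
\begin{itemize}
\item[(i)] $(p,q)$ is admissible;
\item[(ii)] \eqref{main} holds for some $\eta\ge0$ with $\eta(0)>0$;
\item[(iii)] $q>3$, and for some $U$ condition {\rm(P)} holds if $q\ne4$, and condition {\rm(E)} holds if $q=4$.
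\end{itemize}
\end{thm}

In a large region the restriction height alone decides.

\begin{thm}\label{B}
Let $\phi\not\equiv0$ be real-analytic. A pair with $p<4/3$ and $q>4$ is admissible if and only if
\begin{equation}\label{tri}
\frac1{p'}+\frac1q\le\frac1{h^r+1}\qquad\text{and}\qquad\min\{p',q\}>h^r+1.
\end{equation}
If $h^r\ge3$, then \eqref{tri} describes all admissible pairs.
\end{thm}

From now on we write
$$a:=1/p',\qquad b:=1/q,\qquad \theta:=a+b.$$

\begin{remarks}
(a) For $q=p'$, (P) is equivalent to the Knapp condition $\si(U\cap R)\le C|R|^{2/p'}$, in the affine invariant form used by Oberlin \cite{O}. A necessary condition beyond Knapp's also occurs in the $L^p$-$L^q$ extension problem studied in \cite{BMV}.

(b) Section \ref{sum} converts (iii) into finitely many linear inequalities in $(a,b)$. Their coefficients are rational and can be computed from the Puiseux expansions of the roots of $\partial_2^2\phi$ and $\det\phi''$.

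(c) The proof of Theorem \ref{A} does not use Theorem \ref{IM}. We use the latter in Theorem \ref{B}, to identify the critical exponent on the diagonal.
\end{remarks}

\begin{examples}\label{ex}
For $0<a\le b$ the admissible ranges are as follows.
$$
\begin{array}{ll}
\phi=(x_2-x_1^2)^2:&\theta\le\frac37,\quad 2a+4b\le\frac32,\quad b<\frac13;\\[3pt]
\phi=(x_2-x_1^2)^3:&\theta\le\frac13,\quad 3a+5b\le\frac32,\quad (a,b)\ne(\frac1{12},\frac14);\\[3pt]
\phi=x_2^2-x_1^6:&\theta\le\frac25,\quad a+13b\le4;\\[3pt]
\phi=(1+x_1)x_2^2-x_1^6:\quad&\theta\le\frac25,\quad 7a+11b\le4,\quad b<\frac13.
\end{array}
$$
The last two functions have the same Newton polyhedron in adapted coordinates. Hence this polyhedron does not determine the range when $h^r<3$.
\end{examples}

\subsection{Finite type hypersurfaces, and resolvents}

The next theorem does not require Condition (R); compare \cite{LWW} for flat perturbations on the diagonal.

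\begin{thm}\label{C}
Let $\phi$ be smooth and of finite type, $3\le q\le p'$ and $q<\infty$. If $(p,q)$ is admissible, then {\rm(P)} holds for some $U$. Conversely, {\rm(P)} implies that the exponents corresponding to $(sa,sb)$ are admissible for every $0<s<1$.
\end{thm}

Since $q>3$ is always necessary, this determines the closure of the admissible range. For non-analytic $\phi$ we do not decide which boundary points belong to it. All three theorems are also sharp resolvent estimates:

\begin{cor}\label{res}
Let $P$ be a smooth real function with $\nabla P(0)\ne0$ whose zero set near $0$ is $S$. Let $0\le\chi\in C_0^\infty(\RR^3)$ have sufficiently small support, with $\chi(0)>0$. The operators $\chi(D)(P(D)+i\ve)^{-1}$, $\ve\in\RR\setminus\{0\}$, are uniformly bounded from $L^p$ to $L^q$ if and only if $(p,q)$ is admissible.
\end{cor}

\subsection{Organization of the article}

Section \ref{prelim} reduces \eqref{main} to the approximation of a measure by positive functions. In Section \ref{normal} we cut $S$ into charts. Up to an affine map, each chart either has a non-vanishing principal curvature, or lies close to a curve with non-vanishing torsion and has such a curvature on short arcs after re-scaling. Section \ref{single} gives upper and lower bounds for one chart. In Section \ref{sum} we sum the charts without loss, and Section \ref{smooth} treats smooth $\phi$. The necessary conditions and the remaining assertions are proved in Section \ref{nec}.

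\medskip
\noindent{\bf Conventions:} Constants in $\ls$ and $\sim$ may depend on $\phi$, $\eta$ and the exponents, but never on the chart. Cauchy's estimates are used freely, on slightly smaller discs. A sequence is \emph{lacunary} if it is comparable to $X2^{\ga k}$, with $X>0$ arbitrary and $\ga\ne0$ fixed.

\section{Preliminaries: Two interpolation lemmas}\label{prelim}

Let $\|\mu\|_{a,b}=\|\mu\|_{b,a}$ be the norm of $T_\mu:L^p\to L^q$. For an invertible affine map $\A$,
\begin{equation}\label{scale}
\|\A_*\mu\|_{a,b}=|\det\A|^{-\theta}\|\mu\|_{a,b}.
\end{equation}
Suppose that a fixed affine function has modulus $\sim X_k$ on the support of $\mu_k$, with $X_k$ lacunary. Then Littlewood-Paley theory and Minkowski's inequality give
\begin{equation}\label{LP}
\Big\|\sum_k\mu_k\Big\|_{a,b}\ls\sup_k\|\mu_k\|_{a,b},\qquad 0<a,b\le\tfrac12.
\end{equation}
When no such separation is available we use the summation argument of Keel and Tao \cite{KT}.

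\begin{lemma}\label{KT}
Let $0<a,b<1/2$ and let $X_k,Y_k$ be lacunary. If $\|\mu_k\|_{\tilde a,\tilde b}\le KX_k^{\tilde a-a}Y_k^{\tilde b-b}$ at the four points $(\tilde a,\tilde b)=(a\pm\ve,b\pm\ve)$, for some small $\ve>0$, then $\|\sum_k\mu_k\|_{a,b}\ls K$.
\end{lemma}

\begin{proof}
Using the decreasing rearrangement, write $f=\sum f_i$, where $f_i$ lives on a set of measure at most $2^i$, $|f_i|\le\al_i2^{-i/p}$ and $\|\al\|_{\ell^p}\ls\|f\|_p$. Decompose $g\in L^{q'}$ in the same way, with coefficients $\be_j$. The best of the four estimates gives
$$|\langle T_{\mu_k}f_i,g_j\rangle|\le K\al_i\be_j\,2^{-\ve|i-\log_2X_k|}\,2^{-\ve|j-\log_2Y_k|}.$$
The sum in $i,j$ is the product of an $\ell^p$-sequence and an $\ell^{q'}$-sequence in $k$. It is summable because $1/p+1/q'\ge1$.
\end{proof}

The next lemma adapts the argument of \cite{G,BS} to measures whose behavior changes with the scale. Let $V(t)=\max\{v_nt^n:n=2,3,6\}$, where $v_n\ge0$ and $V(1)=1$. Let $J_n$ be the set of dyadic $t\le1$ with $V(t)=v_nt^n$. We say that a positive measure $\nu$ of mass $\ls1$ has \emph{profile} $V$ if for every dyadic $t\le1$ there is an integrable function $\nu_{[t]}\ge0$ with
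$$\|\nu_{[t]}\|_\infty\ls t/V(t),\qquad \|\widehat\nu-\widehat{\nu_{[t]}}\|_\infty\ls t.$$
Put $\Delta_t:=\nu_{[t]}-\nu_{[2t]}$, with $\nu_{[2]}:=0$, and
\begin{equation}\label{Phi}
\Phi(t):=\sup_{t\le s\le1}\ (s/t)^b\,t\,V(t)^{-b}V(s)^{-a}.
\end{equation}
Since $\log V$ is convex in $\log t$, for $t\in J_n$ we have
\begin{equation}\label{slopes}
\Phi(t)={\rm const}\cdot t^{1-(n+1)b}\ \text{ if }na\le b,\qquad \Phi(t)=tV(t)^{-\theta}\ \text{ if }na\ge b.
\end{equation}

\begin{lemma}\label{prof}
Let $\nu$ have profile $V$, and let $0\le a\le b\le1/2$, $b>0$. Then
\begin{itemize}
\item[(a)] $\|\Delta_t\|_{a,b}\ls\Phi(t)$;
\item[(b)] $\|\nu\|_{a,b}\ls\sup_t\Phi(t)$, except that a factor $1+\#J_n$ has to be inserted if $na\le b=1/(n+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Interpolation between $L^1\to L^\infty$ and $L^2\to L^2$ gives $\|\Delta_t\|_{\vt/2,\vt/2}\ls tV(t)^{-\vt}$ for $0\le\vt\le1$. If $\vt\notin\{1/2,1/3,1/6\}$, we sum geometric series and obtain
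\begin{equation}\label{star}
\|\nu_{[t]}\|_{\vt/2,\vt/2}\ls\sup_{t\le s\le1}sV(s)^{-\vt}.
\end{equation}
By positivity, $|\Delta_t|^2\ls tV(t)^{-1}(\nu_{[t]}+\nu_{[2t]})$. Hence \eqref{star} and Plancherel's theorem imply
$$\|\Delta_t\|^2_{\vt/2,1/2}\ls tV(t)^{-1}\sup_{t\le s\le1}sV(s)^{-\vt}.$$
Interpolating with $\|\Delta_t\|_{0,0}\ls t$, we get (a) whenever \eqref{star} holds for $\vt=a/b$.

Now suppose that $\theta=1/n$, $na>b$, and that (a) is known near $(a,b)$. By \eqref{slopes}, Lemma \ref{KT} applies with $X_t=Y_t=1/V(t)$. Thus any sum of terms $\Delta_t$ with $t\in J_n$ has norm $\ls v_n^{-1/n}$, which is the value of $\Phi$ on $J_n$. Since (a) is known near the diagonal, we may take $a=b$ here. This gives \eqref{star} for the three remaining values of $\vt$, and hence (a) in general.

For (b), sum (a) over each $J_n$. By \eqref{slopes} the series is geometric, except in the case just treated and in the case stated in (b).
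\end{proof}

\section{Charts near the roots, and their normal forms}\label{normal}

In this section and the next, $\phi$ is real-analytic and not affine, and $H:=\det\phi''$. As in Phong and Stein \cite{PS}, we decompose according to the distance to a family of roots.

\subsection{Charts and their parameters}

Consider a complex disc $|x_1-x_1^0|<r$ with real center, and finitely many holomorphic functions $z_i(x_1)$ on it, called \emph{roots}. We assume that, in the complex region under consideration, each of $|\partial_2^2\phi|$ and $|H|$ is comparable to a constant (possibly zero) times a product of factors $|x_2-z_i(x_1)|$. A \emph{center} $\psi$ is the holomorphic extension from the real axis of some ${\rm Re}\,z_i$. For each center put
$$\zeta:=\phi(x_1,\psi),\qquad g:=\partial_2\phi(x_1,\psi),\qquad c:=\zeta''/\psi''\quad(\text{if }\psi''\not\equiv0).$$
We call the disc a \emph{base} if each function $F$ in the list
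\begin{equation}\label{list}
\psi-z_i,\qquad\psi'',\qquad g',\qquad \zeta''-g\psi'',\qquad c'
\end{equation}
either vanishes identically or satisfies $|F/F(x_1^0)-1|\le1/100$ on it. Then $|g-c|$ is also essentially constant.

Fix a base, a center $\psi$, a width $\rho>0$ and a real point $x^0=(x_1^0,\psi(x_1^0)+y^0)$ such that $|y^0|\le8\rho$ and $|x_2^0-z_i(x_1^0)|\ge\rho$ for all $i$. The associated \emph{chart} is the map $X(u,v):=(x,\phi(x))$, where
$$x_1=x_1^0+ru,\qquad x_2=\psi(x_1)+y,\qquad y=y^0+\rho v,\qquad|u|,|v|<1/2.$$
Even for complex $u,v$ we have
\begin{equation}\label{dist}
|x_2-z_i(x_1)|\sim\rho+|(\psi-z_i)(x_1^0)|.
\end{equation}
Thus $|H|$ and $|\partial_2^2\phi|\sim\Om:=|\partial_2^2\phi(x^0)|$ are essentially constant on the chart, and $|\partial_2^2\phi|\ls\Om$ for all $|y|\le9\rho$. An \emph{amplitude} is a function $\chi(u,v)\ge0$ with bounded derivatives, supported where $|u|,|v|\le1/4$.

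Over $|u|\le1/4$ there is a partition of unity, off the real roots, whose members have bounded derivatives in such charts. Indeed, given $x$, let $z_i$ be the nearest root and let $\psi$ be its center. Choose a dyadic $\rho$ with $2\rho\le|x_2-z_i|<4\rho$, and choose $y^0\in(\rho/4)\mathbb Z$ nearest to $x_2-\psi(x_1)$. This gives a chart which contains $x$ in $|v|\le1/8$, and $O(1)$ charts occur for each $\rho$. Overlapping charts have comparable widths, and their centers differ by $O(\rho)$ on the complex disc. So the transition maps have bounded derivatives, and we may divide bump functions of $v$ by their sum.

We attach three numbers $\tau,\ell,\om$ to a chart, evaluating all functions at $x^0$. Put $\al:=r^2|\psi''|$ and $\de:=\rho/\al\in(0,\infty]$, and let $\de_0$ be a small constant. If $\de>\de_0$, the chart is \emph{wide}, and
$$\tau:=r\rho\,\big(\rho^2\Om+r\rho|g'|+r^2|\zeta''-g\psi''|\big),\qquad\ell:=1.$$
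Otherwise it is \emph{narrow}, and
\begin{gather*}
\be:=\al r|c'|,\qquad e:=\rho|g-c|+\rho^2\Om,\qquad\be^*:=\max\{\be,e\},\\
\tau:=r\al\be^*,\qquad\ell:=\max\{\de^{1/2},(e/\be^*)^{1/3}\}.
\end{gather*}
The two definitions are comparable when $\de\sim1$, and $\tau>0$ because $\phi$ is not affine. In both cases put
\begin{equation}\label{omega}
\om:=(r\rho)^2|H|^{1/2}\tau^{-1}\ell^{-4}.
\end{equation}
On a narrow chart we write
\begin{equation}\label{G}
\phi(x_1,\psi+y)=\zeta+cy+G,\qquad G=(g-c)y+\int_0^y(y-s)\,\partial_2^2\phi(x_1,\psi+s)\,ds,
\end{equation}
so that $G=O(e)$. A chart is \emph{twisted} if $\ell\le\ell_0$, where $\ell_0$ is another small constant.

\subsection{Normal forms}

For a map $Y(u,v)$ into $\RR^3$ let ${\rm II}=(h_{ij})$, where $h_{ij}:=\det(Y_u,Y_v,\partial_i\partial_jY)$. We call $Y$ a \emph{model surface with parameter $\om$} if it is holomorphic and bounded on a bidisc of radius $\sim1$, and if $|{\rm II}|\gs1$ and $|\det{\rm II}|\sim\om^2$ at real points.

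\begin{prop}\label{nf}
For every chart there is an affine map $\A$ with $|\det\A|=\tau$ such that $Y:=\A^{-1}X$ has the following form.
\begin{itemize}
\item[(a)] If the chart is not twisted, $Y$ is a model surface with parameter $\om$.
\item[(b)] If it is twisted, then $\A$ depends only on the base and on $\psi$, and
$$Y=\ga(u)+Af_2(u)+Zf_3,\qquad A=y/\al=O(\ell^2),\quad Z=G/\be=O(\ell^3).$$
Here $\ga'=f_1$, $f_1'=k_1f_2$, $f_2'=k_2f_3$, $f_3'=0$, $|k_1|\sim|k_2|\sim1$ and $\det(f_1,f_2,f_3)=1$. All these functions are holomorphic and bounded, and the first coordinate of $Y$ is $u$. In the affine coordinates with origin $\ga(u_0)$ and basis $\ell^if_i(u_0)$, the arc $Y(u_0+\ell u,v)$ is a model surface with parameter $\om$, for every real $|u_0|\le1/3$.
\end{itemize}
\end{prop}

\begin{proof}
With $\tilde\phi(x_1,y):=\phi(x_1,\psi+y)$, the matrix ${\rm II}$ of $X$ has the entries
\begin{equation}\label{II}
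r\rho\,\big(r^2(\tilde\phi_{11}-\psi''\tilde\phi_y),\ r\rho\,\tilde\phi_{1y},\ \rho^2\tilde\phi_{yy}\big)
\end{equation}
and determinant $(r\rho)^4H$. By \eqref{omega}, this gives the assertions on $\det{\rm II}$.

\smallskip
{\bf 1. Case: the chart is wide.} Write $\tau=r\rho(e_1+e_2+e_3)$, with the terms ordered as in the definition. Taylor expansion in $y$ shows that the three quantities in parentheses in \eqref{II} are
$$r^2(\zeta''-g\psi'')+O(e_1+e_2),\qquad r\rho g'+O(e_1),\qquad\rho^2\partial_2^2\phi.$$
The sum of their moduli is therefore $\sim e_1+e_2+e_3$ everywhere. As affine coordinates take $u$, the deviation of $x_2$ from the tangent line to $\psi$ divided by $\rho$, and the deviation of $x_3$ from the tangent plane at $x^0$ divided by $e_1+e_2+e_3$. Since $\al\ls\rho$, the second coordinate is $v$ plus a bounded holomorphic function of $u$. The third has bounded Hessian with respect to the first two. This proves (a).

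\smallskip
{\bf 2. Case: the chart is narrow.} Put
$$\ga:=(x_1,\psi,\zeta),\qquad f_1:=\partial_u\ga,\qquad f_2:=\al(0,1,c),\qquad f_3:=\be^*(0,0,1).$$
The differential equations hold with $k_1=r^2\psi''/\al$ and $k_2=\al rc'/\be^*$, and $\det(f_1,f_2,f_3)=\tau$. Let $\A$ send the origin to $\ga(0)$ and the standard basis to the $f_i(0)$; we keep the notation $\ga,f_i$ in the new coordinates. By \eqref{G}, $Y=\ga+(y/\al)f_2+(G/\be^*)f_3$, so the re-scaled arcs are bounded. Put $\de':=\de/\ell^2\le1$ and $\tilde Z:=G/(\be^*\ell^3)$. Since $\tilde\phi_{11}-\psi''\tilde\phi_y=c''y+G_{11}-\psi''G_y$, formula \eqref{II} gives for these arcs
$$h_{11}=-k_1\tilde Z_v+O(\de^{1/2}),\qquad h_{12}=k_2\de'^2+O((\de\de')^{1/2}),\qquad h_{22}=\de'\tilde Z_{vv}.$$
We choose small constants $c_1$, $c_2$, $\de_0$, in this order.

If $\de'\ge c_2$, then $\ell<1$. Hence $\be^*=\be$, $|k_2|\sim1$ and $|h_{12}|\gs1$.

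If $\de'<c_2$, then $\tilde Z=G/e$. When $\rho^2\Om\le c_1e$, \eqref{G} gives $|\tilde Z_v|\sim1$. When $\rho^2\Om>c_1e$, we have $|\tilde Z_{vv}|\sim1$, and
$$\det{\rm II}/h_{22}=-k_1\tilde Z_v+O(c_2^3+\de_0^{1/2}).$$
The left-hand side has essentially constant modulus. Also $|\tilde Z_v|\gs1$ somewhere, because $|\tilde Z_{vv}|\sim1$. Hence $|\tilde Z_v|\sim1$ everywhere, and
\begin{equation}\label{cyl}
\om^2\sim\de/\ell^2\qquad\text{if }\de'<c_2\text{ and }\rho^2\Om>c_1e.
\end{equation}
In both situations $|h_{11}|\gs1$. This proves (b). It also proves (a), since for $\ell>\ell_0$ the re-scaling has bounded distortion.
\end{proof}

In particular $\om\ls1$. Changing the parameters by bounded factors, we assume from now on that $\om\le1$, and that $\ell=1$ on charts which are not twisted. The coordinates in which a chart or one of its arcs is a model surface are called \emph{model coordinates}.

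\section{Estimates for a single chart}\label{single}

Put $\Theta(\la):=(1+\la)^{-1/2}(1+\om^2\la)^{-1/2}$.

\begin{lemma}\label{model}
Let $Y$ be a model surface with parameter $\om$.
\begin{itemize}
\item[(a)] $|\iint e^{-i\xi\cdot Y}\chi\,du\,dv|\ls\|\chi\|_{C^{10}}\Theta(|\xi|)$ for $\chi$ supported in a smaller square.
\item[(b)] Let $\om\le h\le1$, $h>0$. There are $\gs1/h$ boxes $R_i$ of volume $\sim h^3$, each containing a piece of the surface of area $\gs h$, such that the $4R_i$ are disjoint. The $4R_i$ can be placed in a prescribed ball of fixed radius centered on the surface.
\item[(c)] The area measure $\nu$ satisfies $\|\nu*\nu\|_2^2\gs\log(2/\om)$.
\end{itemize}
\end{lemma}

\begin{proof}
Locally, after a rotation, the surface is the graph of a function $F(s,w)$ with $|F_{ss}|\sim1$ and $|\det F''|\sim\om^2$. Let $s(w,\vt)$ solve $F_s=\vt$, and let $\Psi(w,\vt)$ be the corresponding value of $F-\vt s$. Then $\Psi_\vt=-s$, $|s_\vt|\sim1$ and $|\Psi_{ww}|=|\det F''/F_{ss}|\sim\om^2$. For $\xi=(-\la\vt,\xi_2,\la)$, stationary phase in $s$ turns the integral into
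\begin{equation}\label{stat}
|\la|^{-1/2}\int e^{-i(\la\Psi(w,\vt)+\xi_2w)}\tilde\chi(w,\vt)\,dw+O(|\la|^{-3/2}).
\end{equation}
Van der Corput's lemma gives (a) for $\xi$ near the normal directions. Elsewhere we integrate by parts.

Since $\Psi_{ww}=O(\om^2)$ has bounded second derivatives, $s_{ww}=-\partial_\vt\Psi_{ww}=O(\om)$. Thus the strip $|s-s(w,\vt)|\le h$ is straight up to $O(h)$. On it, $F=\vt s+\Psi+O(h^2)$ is affine up to $O(h^2)$. For small $h$, (b) follows by taking $Ch$-separated values of $\vt$. For $h\sim1$ one small cube suffices.

For a fixed bump function, \eqref{stat} has modulus $\gs\la^{-1/2}$ when $\vt$ lies in a small interval, $C\le\la\le\om^{-2}/C$ and $|\xi_2+\la\Psi_w(0,\vt)|\le1/C$. Integrating the fourth power over this set and a small ball at the origin, we get (c) by Plancherel's theorem and positivity.
\end{proof}

Given a chart and an amplitude, let $\nu:=Y_*(\chi\,du\,dv)$. The corresponding measure on $S$ is $r\rho\,\A_*\nu$. Fix an even function $0\le\varphi\in C_0^\infty(\RR^3)$ with integral $1$. On a twisted chart we smooth $\nu$ along the moving frame. For $\ell\le s\le1$ and $\la\ge1$, let $\nu^{s,\la}$ be the image of $\chi(u,v)\varphi(w)\,du\,dv\,dw$ under
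$$(u,v,w)\mapsto Y(u,v)+\la^{-1}\sum_{i=1}^3s^iw_if_i(u).$$
We abbreviate $\nu^\la:=\nu^{\ell,\la}$ and $\nu^\infty:=\nu$.

\begin{lemma}\label{tw}
On twisted charts the following estimates hold.
\begin{itemize}
\item[(a)] $\|\nu^{s,1}\|_\infty\ls s^{-5}$ and $\|\widehat\nu-\widehat{\nu^{s,1}}\|_\infty\ls s$.
\item[(b)] $\|\nu^\la\|_\infty\ls\ell^{-5}\la$ and $\|\widehat\nu-\widehat{\nu^\la}\|_\infty\ls\ell\,\Theta(\la)$.
\item[(c)] Consider charts with a common base and center, and with lacunary $\ell_k$. Let $1\le\la_k\le\la_k'$ and $\la_k\sim\La\ell_k^{\iota}$, where $\iota\notin[2,3]$. Then, uniformly in $\xi$ and $\La$,
$$\sum_k\frac{|\widehat{\nu_k}(\xi)-\widehat{\nu_k^{\la_k'}}(\xi)|}{\ell_k\Theta_k(\la_k)}\ls1.$$
\end{itemize}
\end{lemma}

\begin{proof}
The smoothing kernel has height $\ls\la^3s^{-6}$. Only an interval of $u$ of length $O(s)$ contributes at a given point. If $s=\ell$, the contributing $(u,v)$ have area $\ls\ell\la^{-2}$, because a model surface is immersed. This gives the bounds on the densities.

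Put $S_i(u):=\xi\cdot f_i(u)$ and $W(u):=\la^{-1}(s^iS_i(u))_{i=1}^3$. Then
$$\widehat\nu(\xi)-\widehat{\nu^{s,\la}}(\xi)=\iint e^{-i\xi\cdot Y}\big(1-\widehat\varphi(W)\big)\chi\,du\,dv.$$
The holomorphic functions $S_1/|\xi|$ are bounded, and their $2$-jets are bounded below. On a smaller disc, $S_1$ therefore has $O(1)$ zeros $z$, and $|S_1|\sim|\xi|\prod|u-z|$. Let $D(u):=\min\{1,\min_z|u-z|\}$. Then $|S_1^{(n)}|\ls|S_1|D^{-n}$, so that $|S_2|\ls|S_1|/D$ and $|S_3|\ls|S_1|/D^2$. We split the $u$-integral smoothly into the part where $D\ls s$, and Whitney intervals of length $\sim D\ge Cs$, with $C$ large.

On a Whitney interval,
$$\partial_u(\xi\cdot Y)=S_1+(k_2A+Z_u)S_3=S_1\big(1+O(\ell^2/D^2)\big),$$
with corresponding bounds for higher derivatives. Also $|(D\partial_u)^n(1-\widehat\varphi(W))|\ls(s|S_1|/\la)^2$, where $D$ is frozen. Four integrations by parts bound the total contribution of these intervals by
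\begin{equation}\label{far}
\frac{s^2}{\la^2}\int_{D\ge s}J(D|S_1|)\frac{du}{D^2}\ls\frac s{\la^2},\qquad J(t):=\frac{t^2}{(1+t)^4}.
\end{equation}
The remaining part is $O(s)$, which proves (a).

Now let $s=\ell$, and let $z$ be a zero within distance $O(\ell)$ of the support. At $u={\rm Re}\,z$ we have $|S_1|\ls\ell|S_2|+\ell^2|S_3|$. So in the model coordinates of the nearby arcs, $\xi$ has length comparable to
$$M_z(\ell):=\ell^2|S_2({\rm Re}\,z)|+\ell^3|S_3|,$$
and $|W|\sim M_z/\la$. By Lemma \ref{model}(a), these $O(1)$ arcs contribute at most a constant times
\begin{equation}\label{near}
\ell\min\{1,M_z/\la\}^2\,\Theta(M_z)\ls\ell\,\Theta(\la)\min\{M_z/\la,\la/M_z\}^{1/2}.
\end{equation}
Since $\Theta(\la)\gs1/\la$, this proves (b).

The left-hand sides of \eqref{far} and \eqref{near} decrease in $\la$, so for (c) we may evaluate them at $\la_k$. The functions $S_i$ do not depend on $k$. Since $\iota\notin[2,3]$, the ratios $M_z(\ell_k)/\la_k$ increase or decrease at least geometrically. Hence the terms coming from \eqref{near} are summable. Those coming from \eqref{far} have sum
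$$\ls\int\sum_{k:\,\ell_k\le D}\frac{\ell_k}D\,J(D|S_1|)\frac{du}D\ls\int J(D|S_1|)\frac{du}D.$$
Where $z$ is the nearest zero, $D|S_1|\sim|\xi|D\prod_{z'}(D+|z-z'|)$. This grows at least geometrically through the dyadic values of $D$, so the last integral is $O(1)$.
\end{proof}

Define
$$\ka_n:=\max\{0,\ (n+1)b-1,\ n\theta-1\},\qquad N=N(a,b):=r\rho\,\tau^{-\theta}\ell^{-\ka_6}\om^{-\ka_3}.$$
If $\om=0$, the last factor is $1$ for $\ka_3=0$ and $\infty$ otherwise.

\begin{prop}\label{upper}
The measure $\nu$ has the profile $V(t)=\max\{t^6,\ell^3t^3,\ell^4\om t^2\}$. If $a\le b<1/3$, $b>0$ and $\theta\le1/2$, then
$$\|r\rho\,\A_*\nu\|_{a,b}\ls N,$$
with an additional factor $\log(2/\ell)$ if $6a\le b=1/7$, and $\log(2/\om)$ if $3a\le b=1/4$.
\end{prop}

\begin{proof}
On a twisted chart take $\nu_{[t]}=\nu^{t,1}$ for $t\ge\ell$, and $\nu_{[t]}=\nu^\la$ with $\ell\Theta(\la)\sim t$ for $t<\ell$. Note that then $\ell^{-5}\la\sim t/V(t)$. On other charts take $\nu*\la^3\varphi(\la\,\cdot)$ with $\Theta(\la)\sim t$. Its density is $\ls\la$, and by Lemma \ref{model}(a) the Fourier error is $\ls\min\{1,|\xi|/\la\}^2\Theta(|\xi|)\ls\Theta(\la)$.

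The profile changes its exponent at $t=\ell$ and $t=\ell\om$. So \eqref{slopes} gives $\sup\Phi=\ell^{-\ka_6}\om^{-\ka_3}$, and only $t\ge\ell\om$ matters for this supremum. Now apply Lemma \ref{prof} and \eqref{scale}.
\end{proof}

The matching lower bound comes from boxes.

\begin{lemma}\label{test}
Let $\ell\om\le t\le1$, $t>0$. There are boxes $R_i\subset R$, each $R_i$ containing a part of the chart of $x$-area $\gs r\rho t$, such that the $4R_i$ are disjoint, lie in $|x_1-x_1^0|<r$, and
$$|R|^{-a}\Big(\sum_i\frac{(r\rho t)^q}{|R_i|}\Big)^{1/q}\gs r\rho\,\tau^{-\theta}\Phi(t).$$
All these boxes lie in the image under $\A$ of a fixed cube, which may serve as $R$ if $6a\le b$. If $t\le\ell$, the $4R_i$ can be placed within any small fixed distance of the chart in model coordinates.
\end{lemma}

\begin{proof}
We work with $Y$. If $t>\ell$, an arc of length $\sim t$ lies in a box with sides $\sim t^if_i(u_0)$. If $t\le\ell$, apply Lemma \ref{model}(b) with $h=t/\ell$ to $\sim1/\ell$ separated arcs. In either case we get $\sim1/t$ boxes of volume $\sim V(t)$. The supremum in \eqref{Phi} is attained at $s=t$, $s=\ell$ or $s=1$, and at $s=1$ if $6a\le b$. Accordingly we take for $R$ one of the boxes, a box containing one arc of length $\ell$, or the fixed cube. Then $|R|\sim V(s)$, and $R$ contains $\gs s/t$ of the boxes.
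\end{proof}

\section{Summation of the charts in the analytic case}\label{sum}

We now prove that (iii) implies (i) in Theorem \ref{A}.

\subsection{Dependence on the dyadic parameters}

By a partition of unity homogeneous of degree zero, we may restrict $x$ to a small angle. After a linear change of coordinates this angle lies in $|x_2|\le x_1$, and the lowest order homogeneous parts of $\phi$ and of $H$ (if $H\not\equiv0$) do not vanish at $(0,1)$. By the theorems of Weierstrass and Puiseux, $\partial_2^2\phi$ and $H$ factor as required, and their roots are convergent Puiseux series of size $O(x_1)$. We add the root $2x_1$. The functions in \eqref{list} are Puiseux series too. So for large $j$ the interval $x_1\sim2^{-j}$ is covered by $O(1)$ bases, with $r$ a small multiple of $2^{-j}$.

Thus $\mu$ is a sum of chart measures, with $O(1)$ charts for each $j$ and each width $\rho=2^{-k}\ls r$. For lower bounds we also admit the charts with $y^0=2\rho$. Such a chart exists for every $k\ge j$, after a bounded change of $k$.

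Fix $\psi$. By \eqref{dist}, each parameter which does not vanish identically is comparable to $2^{-E(j,k)}$, where the \emph{exponent} $E$ is continuous, homogeneous and piecewise linear on the cone $k\ge j\ge0$. We cut this cone by finitely many rays, including its two edges, into \emph{sectors} on which all exponents are linear. We include the rays on which the members of one of the pairs
\begin{equation}\label{pairs}
(\rho,|\psi-z_i|),\quad(\rho,\al),\quad(\rho|g-c|,\rho^2\Om),\quad(e,\be),\quad(e,\be\de^{3/2})
\end{equation}
are comparable. Moving along the vertical ray will mean that $j$ is fixed and $k\to\infty$.

Call a chart \emph{regular} if $(j,k)$ is at distance at least $C_0$ from the non-vertical rays, with $C_0$ large. For each $j$ there are $O(1)$ other charts. The members of each pair in \eqref{pairs} contain different powers of $\rho$, so on a regular chart one is much larger than the other. In particular $|y|\sim\rho$. Moreover, if $n$ roots of $\partial_2^2\phi$ are at distance $\ll\rho$ from $\psi$, then $\partial_2^2\phi(x_1,\psi+s)=C(x_1)(s^n+o(\rho^n))$ for $|s|\ls\rho$, as $C_0\to\infty$. Hence $|G|\sim e$ on narrow regular charts, by \eqref{G}.

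A sector is called \emph{twisted} if $\rho\ll\al$ and $e\ll\be$ on its regular charts. These are then twisted, whereas the regular charts of the other sectors are not.

\begin{lemma}\label{sep}
Fix a base, a center and a sector, and consider the regular charts.
\begin{itemize}
\item[(a)] If the sector is not twisted, some affine function on $\RR^3$ has modulus $\sim X_k$ on the $k$-th chart, with $X_k$ lacunary.
\item[(b)] If it is twisted, then $\ell^3\sim{\rm const}\cdot\rho^B$, where $B=3/2$ or $B$ is a positive integer. Unless $H\equiv0$, also $\ell\om$ is comparable to a constant times a positive power of $\rho$.
\item[(c)] Sufficiently small fixed neighborhoods of the charts, taken in model coordinates, are disjoint when the values of $k$ are far apart.
\end{itemize}
\end{lemma}

\begin{proof}
If $\rho\gg\al$, the deviation of $x_2$ from the tangent line to $\psi$ is $y+O(\al)$. If $\rho\ll\al$ and $e\gg\be$, the vertical deviation from the osculating plane of $\ga$ at $u=0$ is $G+O(\be)$. This proves (a). Since these functions, divided by $\rho$ or $e$, are model coordinates, it also proves (c) for such sectors.

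The first claim in (b) follows from the definition of $\ell$. If $B\ge2$, then $(\ell\om)^2\sim\de$ by \eqref{cyl}. If $B\le3/2$, use \eqref{omega}: $\tau$ does not depend on $k$, so $(\ell\om)^2\sim{\rm const}\cdot\rho^{4-2B}|H|$, and $|H|$ contains a non-negative power of $\rho$.

Finally, write a point as $\ga(u)+Af_2(u)+Zf_3$. On the $k$-th twisted chart we have $|A|^{1/2}+|Z|^{1/3}\sim\ell_k$. The functions $A/\ell_k^2$ and $Z/\ell_k^3$ have bounded gradients in model coordinates, which proves (c).
\end{proof}

\subsection{Reduction to linear inequalities}

Let $a\le b<1/3$, $b>0$ and $\theta\le1/2$. Call $(a,b)$ \emph{resonant} if $3a\le b=1/4$. Consider the following conditions, for all centers and all large $j$.
\begin{itemize}
\item[(N1)] $N\ls1$. In the resonant case, $N\ls\om^\ve$ for some $\ve>0$.
\item[(N2)] If $6a\le b$, then $\sum_kN^{1/2}\ls1$ on each twisted sector, uniformly in $j$.
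\item[(N3)] If $a=0$, then the exponent of $N$ is positive on every ray.
\end{itemize}

\begin{prop}\label{PN}
Condition {\rm(iii)} of Theorem \ref{A} implies $\theta\le1/2$ and {\rm(N1)--(N3)}.
\end{prop}

\begin{proof}
Condition (E) implies (P) with $q=4$, because
$$\|\si_R*\si_R\|_2^2\ge\sum_i\|\si_{R_i}*\si_{R_i}\|_2^2\gs\sum_i\si(U\cap R_i)^4/|R_i|.$$
Testing (P) on one tangent box of dimensions $h\times h\times h^2$ gives $\theta\le1/2$. Lemma \ref{test} gives $N\ls1$.

In the resonant case, Lemma \ref{model}(c) shows that an arc of $Y$ has energy $\gs\ell^{-2}\log(2/\om)$. We test (E) on one arc if $6a>b$, and on the whole chart otherwise. This gives $N^4\log(2/\om)\ls1$. So $H\not\equiv0$, and the exponent of $\om$ vanishes on each ray on which that of $N$ does. Both exponents are linear on sectors, and (N1) follows.

If $N$ depends on $k$ in a twisted sector, the series in (N2) is geometric with bounded terms. Suppose that it does not, and that $6a\le b$. Then $\ka_6>0$, so we may take $t\le\ell$ in Lemma \ref{test}, with the same $R$ for all $k$. By Lemma \ref{sep}(c), condition (P) gives $\sum_kN^q\ls1$. Hence the sector does not contain the vertical ray, and $jN^q\ls1$. So $N$ decays exponentially in $j$, which proves (N2).

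If $a=0$, we may use one box $R$ for all charts. Along any ray the boxes of Lemma \ref{test} are separated, either by $x_1$ or by Lemma \ref{sep}(c). Thus $\sum N^q<\infty$ along the ray, and the exponent is positive. The only exception to this separation is the vertical ray of a twisted sector with $\ka_6=0$, where $N={\rm const}\cdot\rho$ anyway.
\end{proof}

\subsection{The summation}

Twisted charts over one base cannot be separated by \eqref{LP}. The following lemma replaces that argument at the critical value $\theta=1/3$. Consider regular charts with a fixed base and center in a twisted sector, one for each $k$. By Lemma \ref{sep}(c) there is a dyadic constant $\la_0$ such that the supports of the $\nu_k^{\La_k}$ have bounded overlap whenever all $\La_k\ge\la_0$.

\begin{lemma}\label{third}
For arbitrary $\La_k\in[\la_0,\infty]$, the measure $\sum_k\ell_k\nu_k^{\La_k}$ has the profile $V(t)=t^3$. Consequently its norm is $\ls1$ when $\theta=1/3$ and $a,b<1/4$.
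\end{lemma}

\begin{proof}
Given $t$, put $\la_k:=\ell_k^4/t^2$. If $\la_k\ge\la_0$, replace $\La_k$ by $\min\{\la_k,\La_k\}$. The resulting terms have bounded overlap and density $\ls\ell_k^{-4}\la_k=t^{-2}$. Since $\ell_k^2\Theta_k(\la_k)\le t$, Lemma \ref{tw}(c) with $\iota=4$ bounds the total Fourier error by $Ct$.

For the remaining $k$ we have $\ell_k\le s:=\min\{1,\la_0^{1/4}t^{1/2}\}$, and we replace $\nu_k^{\La_k}$ by $\nu_k^{s,1}$. By Lemma \ref{tw}(a),(b), the total density is $\ls\sum\ell_ks^{-5}\ls t^{-2}$, and the total error is $\ls\sum\ell_ks\ls t$. The last assertion follows from Lemma \ref{prof}.
\end{proof}

\begin{prop}\label{NT}
Conditions {\rm(N1)--(N3)} imply that $(p,q)$ is admissible.
\end{prop}

\begin{proof}
If $\theta=1/2$, then $N\sim|H|^{-1/4}$, so $H(0)\ne0$. Then $S$ is itself a model surface, and the proof of Proposition \ref{upper} applies to it. So let $\theta<1/2$.

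For a twisted chart let $\rho_*$ be the largest width for which $\de\le\de_0$ and $e\le\be$. At this width $\ell\sim1$, and $\tau$ is the same as at the width $\rho$. Moreover $\ell\gs(\rho/\rho_*)^C$. Hence (N1) at the width $\rho_*$ gives
\begin{equation}\label{k0}
N\ls\rho/\rho_*\ls\ell^{1/C}\qquad\text{if }\ka_6=0.
\end{equation}
By (N1) and \eqref{k0}, the logarithms in Proposition \ref{upper} are $\ls N^{-1/2}$. So every chart measure has norm $\ls N^{1/2}\ls1$. If $a=0$, we sum by (N3).

Let $a>0$. By \eqref{LP}, applied to $x_1$, we may fix $j$. We may then fix a base, a center and a sector, and consider regular charts, one for each $k$, with measures $\mu_k$. If the sector is not twisted, we use \eqref{LP} and Lemma \ref{sep}(a). If it is twisted and $\ka_6=0$ or $6a\le b$, we use \eqref{k0} or (N2).

There remains a twisted sector with $6a>b$ and $\ka_6=6\theta-1>0$. Near $(a,b)$ we then have
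\begin{equation}\label{Nloc}
N=r\rho\,\ell\,(\tau\ell^6)^{-\theta}\om^{-\ka_3},
\end{equation}
where $\ka_3$ is extended symmetrically across the diagonal. The function $\ka_3$ is locally affine outside three segments, which are treated in the last three cases.

\smallskip
{\bf 1. Case: $\ka_3$ is affine near $(a,b)$.} By Proposition \ref{upper} and \eqref{Nloc}, the estimates required in Lemma \ref{KT} hold with $X_k$ and $Y_k$ of the form $(\tau\ell_k^6\om_k^n)^{-1}$, $n\in\{0,3,4\}$. If $H\equiv0$, only $n=0$ occurs. These sequences are lacunary by Lemma \ref{sep}(b).

\smallskip
{\bf 2. Case: $3a\le b=1/4$.} For $(\tilde a,\tilde b)$ close enough to $(a,b)$ we have
$$\|\mu_k\|_{\tilde a,\tilde b}\ls N(a,b)\,\om_k^{-\ve}(\tau\ell_k^6)^{\theta-\tilde a-\tilde b}.$$
By (N1), Lemma \ref{KT} applies again.

\smallskip
{\bf 3. Case: $\theta=1/3$, $b<1/4$.} Here $r\rho_k\tau^{-\theta}=N_k\ell_k$. We absorb the bounded numbers $N_k$ into the amplitudes and apply Lemma \ref{third}.

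\smallskip
{\bf 4. Case: $b=3a>1/4$.} Here $N_k=r\rho_k\tau^{-\theta}\ell_k^{1-8b}\om_k^{1-4b}$ and $\om_k>0$. We may take $\om_k$ dyadic. Write
$$\nu_k=\nu_k^{\la_0}+\sum_{l\in\mathbb Z}\Delta_{k,l},\qquad\Delta_{k,l}:=\nu_k^{2\la}-\nu_k^{\la},\quad\la=\la_{k,l}:=2^l\om_k^{-2},$$
where terms with $\la<\la_0$ are omitted. The function $\nu_k^{\la_0}$ may serve as $\nu_{[t]}$ for $t\sim\ell_k$. By Lemma \ref{prof}(a) its norm is $\ls\ell_k^{1-6(\tilde a+\tilde b)}$ near $(a,b)$. So these terms are summed by Lemma \ref{KT}.

Fix $l$, and put $t_k:=\ell_k\Theta_k(\la_{k,l})$ and $w_k:=(\ell_k^{-6}\la_{k,l})^{1/2}$. By Lemma \ref{sep}(b), $\la_{k,l}\sim\La\ell_k^\iota$ with $\iota<2$. For complex numbers $|c_k|\le1$, Lemma \ref{tw}(c) therefore gives
$$\Big\|\sum_kc_kt_k^{-1}\Delta_{k,l}\Big\|_{0,0}\ls1.$$
Bounded overlap and Lemma \ref{tw}(b) give
$$\Big|\sum_kc_kw_k^{-1}\Delta_{k,l}\Big|^2\ls\sum_k\ell_k\big(\nu_k^{\la_{k,l}}+\nu_k^{2\la_{k,l}}\big).$$
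By Lemma \ref{third} at $(1/6,1/6)$, it follows that $\|\sum_kc_kw_k^{-1}\Delta_{k,l}\|_{1/6,1/2}\ls1$. Since $(a,b)=2b\,(1/6,1/2)$, Stein's interpolation theorem for the family $\sum_kc_kt_k^{z-1}w_k^{-z}\Delta_{k,l}$ yields
$$\Big\|\sum_kr\rho_k\A_*\Delta_{k,l}\Big\|_{a,b}\ls\sup_kr\rho_k\tau^{-\theta}t_k^{1-2b}w_k^{2b}\ls\min\{2^{l(2b-1/2)},2^{l(3b-1)}\}\sup_kN_k.$$
This is summable in $l$, because $1/4<b<1/3$.
\end{proof}

\section{The case of smooth hypersurfaces}\label{smooth}

We prove the sufficiency in Theorem \ref{C}, approximating $\phi$ by polynomials on small squares as in \cite{L}. Decompose $\mu=\sum\mu_\La$ over dyadic $\La\ge1$, with $\widehat{\mu_\La}$ smoothly localized to $1+|\xi|\sim\La$. Since $S$ is of finite type, $\|\mu_\La\|_{0,0}\ls\La^{-\ve_0}$ for some $\ve_0>0$ (see \cite[Ch.~VIII]{St}). By interpolation it suffices to show that (P) implies $\|\mu_\La\|_{a,b}\ls_\ve\La^{3\ve}$ for small $\ve$ and large $\La$. Errors of size $O(\La^{-5})$ in $\widehat\mu$ are negligible, by Young's inequality.

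Split $\eta$ into $O(\La^{2\ve})$ pieces supported in squares $Q$ of side $\La^{-\ve}$. Fix $M>30/\theta$. On $2Q$ we have $\phi=P+O(\La^{-M})$, with a Taylor polynomial $P$ whose degree depends only on $\ve$ and $M$. We may replace $\phi$ by $P$ in the measure. Condition (P) for a single box shows that $P$ is not affine.

Take as roots those of $\partial_2^2P$ and $\det P''$ (omitting a polynomial which vanishes identically), and the two constants describing the horizontal sides of $2Q$. The functions in \eqref{list}, and the leading coefficients in $x_2$ of the two polynomials, are algebraic of bounded degree. Outside a set $\Sigma\subset\mathbb C$ of $O(1)$ points, the roots are locally holomorphic, and each of these functions is either identically zero or locally holomorphic without zeros. We add the endpoints of the $x_1$-interval of $2Q$ to $\Sigma$. By Montel's theorem, holomorphic functions which omit $0$ and take the value $2$ boundedly often form a normal family. Hence a disc is a base if its radius is a small fixed multiple of its distance to $\Sigma$.

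Discarding a set of area $O(\La^{-10})$, we are left with $O(\log^2\La)$ charts with $r,\rho\gs\La^{-10}$. Because of the constant roots, these charts lie over $2Q$. By \eqref{dist} and Cauchy's estimates, the cut-off function of $Q$ has bounded derivatives in them. The constants in Sections \ref{normal} and \ref{single} depend only on the degree of $P$ and on the amplitudes. In each chart we may replace $\nu$ by $\nu_{[t_*]}$ with $t_*=\La^{-10}$. By Lemma \ref{prof}(a), it remains to show that
\begin{equation}\label{need}
r\rho\,\tau^{-\theta}\Phi(t)\ls1\qquad\text{for }t_*\le t\le1.
\end{equation}
Since $b\le1/3$ and $\theta\le1/2$, we may assume by \eqref{slopes} that $t\ge\ell\om$.

Let $R_i\subset R$ be the boxes of Lemma \ref{test} for the graph of $P$. They have bounded diameter: the convex hull of the image of $Y$ contains a ball of radius $\gs1$, so $\A$ has bounded linear part. Let $w$ be the smallest width of $R_i$. The $C\La^{-M}$-neighborhood of $R_i$ contains a piece of $S$ of area $\gs r\rho t\gs\La^{-30}$. So (P) gives $\La^{-30}\ls(w+\La^{-M})^\theta$, and hence $w\gg\La^{-M}$. The neighborhood is therefore contained in $2R_i$. Applying (P) to the boxes $2R_i\subset2R$, we obtain \eqref{need}. \qed

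\section{Necessary conditions, and proof of Theorem \ref{B}}\label{nec}

\subsection{Necessary conditions}

Let $\phi$ be smooth, and assume \eqref{main} with $\eta\gs1$ on $U$. Taking $\widehat f=1$ on the support of $\mu$, we see that $\widehat\mu\in L^q\cap L^\infty$. If $q\le3$, H\"older's inequality then gives $\|\mu*\la^3\varphi(\la\,\cdot)\|_2^2=o(\la)$ as $\la\to\infty$. This is impossible, because the function has fixed mass and lives on a set of measure $O(1/\la)$. So $q>3$.

For a box $R$ let $\chi_R$ be an affine image of a fixed bump function, with $1_R\le\chi_R\le1_{2R}$. Put $F:=\mathcal F^{-1}(\chi_R\mu)$, so that $\|F\|_q\ls|R|^a$. For $q=4$ this gives (E), by Plancherel's theorem and positivity. If the $2R_i$ are disjoint, interpolation between $L^2$ and $L^\infty$ gives $\sum_i\|\chi_{R_i}(D)F\|_q^q\ls\|F\|_q^q$. By Bernstein's inequality,
$$\|\chi_{R_i}(D)F\|_q\gs|R_i|^{-1/q}\,|\chi_{R_i}(D)F(0)|\gs|R_i|^{-1/q}\mu(R_i).$$
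This proves (P). Together with Propositions \ref{PN} and \ref{NT} and Section \ref{smooth}, it completes the proofs of Theorems \ref{A} and \ref{C}. It also shows that, for analytic $\phi$, admissibility is equivalent to (N1)--(N3).

\subsection{Proof of Theorem \ref{B}}

Put $\theta_c:=1/(h^r+1)$. By duality, interpolation and Theorem \ref{IM}, every admissible pair satisfies $\theta\le\theta_c$. Suppose that $\theta_c\le1/4$ and that $(a,b)=(0,\theta_c)$ is admissible. Since $N(\theta_c/2,\theta_c/2)\le N(0,\theta_c)$, condition (N3) shows that $N(\theta/2,\theta/2)\ls1$ for some $\theta>\theta_c$. By Proposition \ref{NT} this contradicts Theorem \ref{IM}. This proves the necessity assertions.

For sufficiency let $0<a\le b<1/4$ and $\theta\le\theta_c$, so that $b<\theta_c$. The case $a=0$ will follow by Bernstein's inequality. If $\ka_6=0$, if $6a>b$, or if the chart is not twisted, then $N(a,b)=N(\theta/2,\theta/2)$. This is $\ls1$ by Theorem \ref{IM}. If $\ka_6=0$, (N2) follows from \eqref{k0}.

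There remain the twisted charts, with $6a\le b$ and $b>1/7$. On a twisted sector,
$$N=r\rho\,\tau^{-\theta}\ell^{1-7b}\sim{\rm const}\cdot\rho^{1-B(7b-1)/3}.$$
If all these powers of $\rho$ are positive, then $N$ decreases geometrically from its value at $\rho_*$, and (N1), (N2) hold. The power is positive for $B\le4$, since $b<1/4$. So it suffices to prove that
\begin{equation}\label{B5}
\theta_c\le\frac{B+3}{7B}\qquad\text{if some twisted sector has }B\ge5.
\end{equation}
We shall use that $\si(U\cap R)\ls|R|^{\theta_c}$, by Theorem \ref{IM} and (P).

Let $r\to0$ along an interior ray of this sector. Write $\psi=d_1x_1+d_mx_1^m+\cdots$, with $m>1$ and $d_m\ne0$, so that $\al\sim r^m$. Exactly $B-2$ roots of $\partial_2^2\phi$ lie at distance $o(\rho)$ from $\psi$. Regarding $e$ as a function of the width, we get
$$(\rho'/\rho)^Be(\rho)\ls e(\rho')\ls\rho'^B\qquad(\rho\le\rho'\le\al).$$
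In particular $\be\le e(\rho)\de^{-3/2}=o(e(\al))$. Since $g\to0$ and $|g-c|\le e/\rho\to0$, the Puiseux series $c$ tends to $0$. Hence $|c|\ls r|c'|$. As $\zeta=O(x_1^2)$, we also have $|\zeta|\sim\al|c|\ls\be$. So \eqref{G} gives
\begin{equation}\label{small}
|\phi(x_1,\psi+y)|\ls e(\rho')+o(e(\al))\qquad\text{for }|y|\le\rho'.
\end{equation}

If $m$ is not an integer, the conjugates of these $B-2$ roots under $x_1\mapsto e^{2\pi i}x_1$ are $B-2$ further roots, at distance $O(\al)$ from $\psi$. Then $e(\al)\ls\al^{2B-2}$. By \eqref{small}, a box of volume $\sim r\al^{2B-1}$ contains area $\gs r\al$. Therefore
$$\theta_c\le\frac{1+m}{1+(2B-1)m}\le\frac1B\le\frac{B+3}{7B}.$$

If $m\ge2$ is an integer, expand $\phi$ in $x_1$ and $y:=x_2-d_1x_1-d_mx_1^m$, with weights $1$ and $m$. For $y=sx_1^m$ with $s$ small, \eqref{small} gives $|\phi|\ls x_1^{mB}(|s|^B+o(1))$. Thus $\phi$ is a multiple of $y^B$ plus terms of weight at least $mB+1$. The surface over $|x_1|\le r$, $|y|\le r^{m+1/B}$ then lies in a box of volume $\sim r^{1+m}r^{mB+1}$. Therefore
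$$\theta_c\le\frac{1+m+1/B}{2+m+mB}\le\frac{3B+1}{B(2B+4)}\le\frac{B+3}{7B}.$$
The last inequality is equivalent to $(2B-1)(B-5)\ge0$. This proves \eqref{B5} and the theorem. \qed

\subsection{The examples, and proof of Corollary \ref{res}}

In Examples \ref{ex} the required factorizations hold in the given coordinates, interchanged near the $x_2$-axis. The partition contains no twisted charts, so Proposition \ref{NT} only needs (N1) on the charts of the partition. With $r\sim|x|$, their parameters are as follows.
$$
\begin{array}{llll}
\phi&\text{widths}&\tau&\om^2\\[2pt]
(x_2-x_1^2)^n&\rho\ls r&r\rho^n\max\{\rho,r^2\}\quad&\min\{\rho/r^2,r^2/\rho\}\\[2pt]
x_2^2-x_1^6&\rho\ls r&r^3\rho&\rho^6/r^2\\[2pt]
(1+x_1)x_2^2-x_1^6\quad&r^2\ls\rho\ls r\quad&r\rho^3&r^2
\end{array}
$$
Evaluating (N1) on the rays gives the stated ranges. For $n=3$ the point $(1/12,1/4)$ is resonant, and on the vertical ray $N\sim1$ while $\om\to0$.

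\begin{proof}[Proof of Corollary \ref{res}]
The difference of the multipliers for $\ve$ and $-\ve$ tends to a constant times $\chi|\nabla P|^{-1}\si$ as $\ve\to0$. This gives necessity, since any smooth density supported near $0$ is obtained from this one by a smooth multiplier.

Conversely, we may assume that $P=(x_3-\phi)/w$ with $w>0$ smooth, and that $\ve>0$; the other signs are analogous. Then
$$\frac\chi{P+i\ve}=-i\int_0^\infty\chi w^2e^{-sw}\int_0^{s/\ve}e^{it(x_3-\phi)}\,dt\,ds.$$
The kernel of the multiplier $\chi w^2e^{-sw}$ has $L^1$-norm decaying exponentially in $s$. The inner integral, multiplied by a cut-off function in $(x_1,x_2)$, corresponds to the kernel of some $T_\mu$ truncated to an interval in the third variable. Since $p<q$, these truncations are uniformly bounded, by the lemma of Christ and Kiselev \cite{CK}.
\end{proof}

\end{document}
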